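\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\mathfrak{d}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{Alexander polynomials, roots of large order, and pencils}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be a reduced complex plane curve with $N$ irreducible components. We show that there is an absolute constant $m_0$ such that every root of order $m\geq m_0$ of the Alexander polynomial of $C$ has multiplicity at most $\max\{6,N\}$. Nothing is assumed about the degree or the singularities of $C$. More precisely, such a root of multiplicity at least $7$ comes from a pencil. It follows that the classical necessary conditions, which characterize the Alexander polynomials of irreducible Hurwitz curves, do not characterize those of irreducible algebraic curves. The proof shows that, in the absence of a pencil, the abelian integrals of the cyclic multiple plane satisfy an Euler--Poisson--Darboux equation.
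\end{abstract}

\maketitle

\section{Introduction}

Let $f:\C^2\to\C$ be a reduced polynomial of degree $d$, transversal at infinity. Set $\U=\C^2\setminus f^{-1}(0)$, let $C\subset\CP^2$ be the closure of $f^{-1}(0)$, and let $N$ be the number of irreducible components of $C$. The first rational homology group of the infinite cyclic cover $\U^c$ is a semi-simple torsion $\Q[t,t^{-1}]$-module. Its order $\Delta(t)$ is the \emph{Alexander polynomial} of $C$. We write $r(\lambda)$ for the multiplicity of $\lambda$ as a root of $\Delta$.

The roots of $\Delta$ are $d$-th roots of unity, and $r(1)=N-1$. Up to a power of $t-1$, the polynomial $\Delta$ divides the product of the local Alexander polynomials; see \cite{L82,Oka}. Liu and Maxim \cite{LM} refined this divisibility theorem to inequalities between spectral pairs. These upper bounds depend on the degree or on the singularities. They leave open the \emph{realization problem}: which polynomials occur when the curve is allowed to be arbitrary? (See the list of problems \cite{L07}.)

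If $C$ is irreducible, then $\Delta$ is a product of cyclotomic polynomials with $\Delta(1)=1$. Kulikov \cite{K2} proved that each such product is the Alexander polynomial of an irreducible Hurwitz curve, a topological analogue of a plane curve defined by braid monodromy. In this paper we find a further restriction in the algebraic case.

In Section 2, we reduce the main results to a statement about holomorphic $1$-forms on cyclic multiple planes. Section 3 derives a partial differential equation for their primitives, and Section 4 studies its algebraic solutions. The proof is completed in Section 5.

\subsection{Roots of large order}

\begin{thm}\label{t1}
There is an absolute constant $m_0$ with the following property. For every reduced plane curve with $N$ irreducible components, and every root of unity $\lambda$ of order $m\geq m_0$, we have
$$r(\lambda)\leq\max\{6,N\}.$$
\end{thm}

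For each $N\geq6$ the bound is attained for infinitely many $m$; see Example \ref{ex}. Theorem \ref{t1} is a consequence of the following structure theorem.

\begin{thm}\label{t2}
Let $\lambda$ have order $m\geq m_0$, and assume that $r=r(\lambda)\geq7$. Then there are a pencil $\pi:\CP^2\dashrightarrow\CP^1$ with irreducible general member, and rational functions $R$ on $\CP^1$ and $h$ on $\CP^2$, such that
$$f=R(\pi)\,h^m$$
and the order of $R$ is not divisible by $m$ at exactly $r+2$ points of $\CP^1$. Moreover, $r\leq N$.
\end{thm}

Let $\Phi_m$ be the $m$-th cyclotomic polynomial. Recall that $\Phi_m(1)=1$ if $m>1$ is not a prime power.

\begin{cor}\label{c1}
If $m\geq m_0$, then $\Phi_m^7$ does not divide the Alexander polynomial of any irreducible plane algebraic curve. In particular, infinitely many Alexander polynomials of irreducible Hurwitz curves are not Alexander polynomials of plane algebraic curves.
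\end{cor}

The multiplicity $r(e^{2\pi i\alpha})$, for $0<\alpha<1$, is the sum of the spectral pairs $h_\alpha^{1,0}$ and $h_\alpha^{0,1}$ of $H^1(\U^c)$. So Theorem \ref{t1} bounds these numbers, for $\alpha$ of large denominator, without reference to $d$ or to the local spectral pairs. By the Lefschetz theorem, it also gives the following.

\begin{cor}\label{c2}
Let $F$ be the Milnor fiber of a reduced homogeneous polynomial in at least three variables, with $N$ irreducible factors. If $\lambda$ has order at least $m_0$, then $\dim H^1(F;\C)_\lambda\leq\max\{6,N\}$.
\end{cor}

\begin{remark}
The constant $m_0$ is effective, but we have not computed it, and we do not claim that $6$ is optimal. Our method gives no result for the finitely many orders $m<m_0$. In particular, we do not know whether the multiplicity of $\Phi_6$ is bounded on irreducible curves with arbitrary singularities.
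\end{remark}

\subsection{Earlier work and the method of proof}

The model for Theorem \ref{t2} is the theorem of de Franchis, that irregular double planes come from pencils. For covers of higher degree the Albanese image can be a surface; see \cite{CC,K1}. Kulikov \cite{K1} determined the Alexander polynomials of irreducible curves of Albanese dimension one. The relation between multiplicities and orbifold pencils was studied by Artal Bartolo, Cogolludo-Agust\'in and Libgober \cite{ACL}. For curves with nodes and cusps, bounds linear in $d$ are due to Cogolludo-Agust\'in and Libgober \cite{CL} and to Kloosterman \cite{Kl}. For essential line arrangements, Xie, Yu and Zheng \cite{XYZ} recently showed that all roots have order at most five.

When $m$ is large, some Galois conjugate of $\lambda$ is close to $-1$. The corresponding abelian integrals vanish along $C$ to an order close to $1/2$. If there is no pencil, a Wronskian gives a second order equation for them, whose symbol has degree much smaller than $d$. A function of small degree cannot vanish on a large part of $C$, and this identifies the equation as an Euler--Poisson--Darboux equation \cite{Da}. Its homogeneous solutions are hypergeometric, and very few of them are algebraic. This forces a second Wronskian to have too many zeros.

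The use of small functions is borrowed from value distribution theory. Lemma \ref{schwarz} is a special case of the lists of Schwarz and Kimura \cite{Ki}. The Gauss--Manin argument in Proposition \ref{log} is close in spirit to the work of Cousin and Pereira \cite{CP} on transversely affine foliations.

\medskip
\noindent{\it Convention:} The order of a vector of functions is the least order of its entries.

\section{Preliminaries}

\subsection{Cyclic multiple planes}

Let $x_1,x_2$ be the affine coordinates. Fix a divisor $m>2$ of $d$, and let $Y$ be a smooth projective $\mu_m$-equivariant model of the surface $w^m=f$. The cover is unramified along the line at infinity. If $\lambda$ has order $m$, then $r(\lambda)=\dim H^1(Y;\C)_\lambda$; see \cite{L82,LV}. This number is the same for all such $\lambda$, and we denote it by $r$.

For a fraction $\beta=j/m\in(0,1)$ in lowest terms, let $V_\beta$ be the space of holomorphic $1$-forms on $Y$ which are $w^j$ times a rational form on $\CP^2$. The Hodge decomposition gives
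\begin{equation}\label{hodge}
r=\dim V_\beta+\dim V_{1-\beta}.
\end{equation}
We regard $\eta\in V_\beta$ as a closed multivalued holomorphic form on $\CP^2\setminus C$, and write locally $\eta=dg$. Near a smooth point of $C$, take coordinates $(x,y)$ with $C=\{y=0\}$. The cover has coordinates $(x,y^{1/m})$ there, and $g$ can be chosen to be an eigenfunction. Thus
\begin{equation}\label{local}
g=y^\beta u(x,y),\qquad u\ \text{holomorphic}.
\end{equation}

The product of a power of $w$ with a rational function, or with a rational pluricanonical form, has a divisor with rational coefficients. Its degree is $0$ for a function, and negative for a pluricanonical form.

\begin{lem}\label{wedge}
Let $\eta\in V_\beta$ and $\eta'\in V_{\beta'}$. Then $\eta\wedge\eta'=f^{\beta+\beta'-1}q\,dx_1\wedge dx_2$, where $q$ is a polynomial of degree at most $(1-\beta-\beta')d-3$. In particular, $\eta\wedge\eta'=0$ if $\beta+\beta'\geq1$.
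\end{lem}

\begin{proof}
By \eqref{local}, the product has order at least $\beta+\beta'-1$ along $C$. It is holomorphic elsewhere on $\CP^2$.
\end{proof}

\subsection{Pencils}

\begin{lem}\label{pencil}
Assume that $r\geq2$ and that any two forms in $V_\beta\oplus V_{1-\beta}$ have zero wedge product. Then the conclusions of Theorem \ref{t2} hold.
\end{lem}

\begin{proof}
By the Castelnuovo--de Franchis theorem, all these forms are pulled back by a fibration $Y\to\Gamma$ with connected fibers. The fibers are the leaves of an eigenform, so the fibration is equivariant. The action of $\mu_m$ on $\Gamma$ is faithful, since it is so on $V_\beta\oplus V_{1-\beta}$. The induced map $\pi:\CP^2\dashrightarrow\Gamma/\mu_m=\CP^1$ has irreducible general member.

Generate $\C(\Gamma)$ over $\C(\CP^1)$ by an eigenfunction $v$ with the same character as $w$. Then $v^m=R$ and $w/v=h$ are rational on $\CP^1$ and $\CP^2$, respectively, and $f=R(\pi)h^m$. If $\Gamma\to\CP^1$ has $k$ branch points, then $r=\dim H^1(\Gamma;\C)_\lambda=k-2$.

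Let $b$ be a branch point and $e=\ord_bR$. If the member $\pi^{-1}(b)$ contains no component of $C$, then all its multiplicities are divisible by $m/\gcd(e,m)>1$. A pencil of plane curves with irreducible general member has at most two multiple members \cite[Section 2.2]{CL}. Hence $k\leq N+2$.
\end{proof}

\begin{example}\label{ex}
Let $p\neq q$ be primes greater than $N$, let $F,G$ be general polynomials of degrees $q,p$, and set $f=\prod_{i=1}^N(F^p-a_iG^q)$ with general $a_i$. Take $m=pq$, $\pi=F^p/G^q$ and $R(t)=t^e\prod(t-a_i)$, where $q\mid e$ and $p\mid e+N$. Then $f/R(\pi)$ is an $m$-th power, and $v^m=R$ has $N+2$ branch points. So $r\geq N$.
\end{example}

\subsection{Reduction to one eigenspace}

The rest of the paper is devoted to the following result.

\begin{thm}\label{main}
There is an absolute constant $\delta_0>0$ with the following property. If $0<1-2\beta\leq\delta_0$ and $V_\beta$ contains two forms with non-zero wedge product, then $\dim V_\beta\leq6$.
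\end{thm}

\begin{proof}[Proof of Theorems \ref{t1} and \ref{t2}]
Let $m\geq m_0:=\max\{7,4/\delta_0\}$ and $r\geq7$. Take $j=(m-1)/2$ if $m$ is odd, $j=m/2-1$ if $4\mid m$, and $j=m/2-2$ otherwise. Then $j$ is prime to $m$, and $\beta=j/m$ satisfies $0<1-2\beta\leq4/m$.

If $V_{1-\beta}$ contains a non-zero form, then by Lemma \ref{wedge} all forms in $V_\beta\oplus V_{1-\beta}$ are pointwise proportional to it. Otherwise $\dim V_\beta=r\geq7$ by \eqref{hodge}, and all wedge products vanish by Theorem \ref{main}. In both cases Lemma \ref{pencil} applies.
\end{proof}

\section{The differential equation}

We prove Theorem \ref{main} by contradiction. From now on, $V\subset V_\beta$ is a $7$-dimensional subspace containing two forms with non-zero wedge product. We write $g\in V$ when $dg\in V$, and set
$$\delta=1-2\beta,\qquad\ep=\delta d.$$
By Lemma \ref{wedge}, $\ep\geq3$. All implied constants in the notation $O(\cdot)$ are absolute. We take $\delta_0\leq1/10$ so small that each of the finitely many quantities $O(\ep)$ which occur below is less than $d/10$ in absolute value.

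\subsection{A Wronskian}

\begin{lem}\label{fol}
Let $\partial\neq0$ be a polynomial vector field of degree $O(\ep)$. The components of $C$ to which $\partial$ is tangent have total degree $d'\leq d/2+O(\ep)$.
\end{lem}

\begin{proof}
Some $g\in V$ has $\partial g\neq0$. By \eqref{local}, this function has order at least $\beta$ along the tangent components, and at least $\beta-1$ along the others. Its only other pole is at infinity, of order $O(\ep)$. Hence $\beta d'-(1-\beta)(d-d')\leq O(\ep)$.
\end{proof}

Each derivative of $g$ depends linearly on $g\in V$, so it can be viewed as a function with values in $V^*$. We will use the following observation.

\begin{remark}\label{stable}
Suppose that the span of some derivatives, over the field of local meromorphic functions, contains the first derivatives and is stable under differentiation. Then it is spanned by constant vectors. An element of $V$ killed by these vectors has $dg=0$, so the span has rank $7$.
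\end{remark}

In the coordinates of \eqref{local}, the five operators
\begin{gather*}
L_1=\partial_x,\qquad L_2=y\partial_y,\qquad L_3=\partial_x^2,\\
L_4=\partial_x\partial_y-\frac\beta y\partial_x,\qquad L_5=y\partial_y^2+(1-\beta)\partial_y
\end{gather*}
preserve the space of functions $y^\beta u$ with $u$ holomorphic. Their matrix with respect to $\partial_x,\partial_y,\partial_x^2,\partial_x\partial_y,\partial_y^2$ has determinant $y^2$.

\begin{lem}\label{rank}
The five derivatives of orders $1$ and $2$ span a space of rank $4$.
\end{lem}

\begin{proof}
The determinant of these derivatives, taken on five elements of $V$, is a multivalued $4$-canonical form. It is holomorphic off $C$ and has order at least $5\beta-2>0$ along $C$, so it vanishes. Rank $2$ is excluded by Remark \ref{stable}.

Suppose that the rank is $3$, and let $\Lambda\subset V^*$ be the moving plane spanned by the first derivatives. The symbols of the second order operators which send $g$ into $\Lambda$ form a $2$-dimensional space of binary quadratic forms. If these had no common factor, they would generate all cubic forms, contrary to Remark \ref{stable}. Their common factor is a direction field along which $\Lambda$ is constant.

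The plane $\Lambda$ itself is not constant. So some quotient $\phi=(\eta_3\wedge\eta_4)/(\eta_1\wedge\eta_2)$ of its Pl\"ucker coordinates is a non-constant rational function. It has degree at most $\ep$ by Lemma \ref{wedge}, and $\Lambda$ is constant on each component of a general level curve of $\phi$. Hence some non-zero $\eta=dg\in V$ vanishes along a smooth fiber of the Stein factorization of $\phi$, on a blow-up of $Y$. Its cohomology class then vanishes on every smooth fiber, and so $\eta\wedge d\phi=0$.

By \eqref{local}, the holomorphic function $g^m$ vanishes on $C$, and it is a first integral of the foliation $d\phi=0$. This foliation is therefore tangent to all of $C$, which contradicts Lemma \ref{fol}.
\end{proof}

Choose four elements of $V$ on which the rank is $4$. Form the $5\times5$ determinant of the derivatives of these four and of an arbitrary fifth function, and multiply it by $f^{2-4\beta}$. This defines a differential operator $P$ with rational coefficients which kills $V$. Its symbol is non-zero, since the first derivatives are independent. Near a smooth point of $C$ we have
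\begin{equation}\label{Ploc}
P=\gamma_1L_1+\dots+\gamma_5L_5,\qquad\gamma_i\ \text{holomorphic}.
\end{equation}
The derivatives of $g$ with respect to $x_1,x_2$ are bounded at the general point at infinity. It follows that
$$P=p_{11}\partial_{x_1}^2+2p_{12}\partial_{x_1}\partial_{x_2}+p_{22}\partial_{x_2}^2+\frac{q_1}f\partial_{x_1}+\frac{q_2}f\partial_{x_2},$$
with polynomials $p_{ij}$ of degree at most $2\ep$ and $q_i$ of degree at most $d+2\ep$. After a linear change of coordinates, $p_{11}\neq0$.

By \eqref{Ploc}, the symbol of $P$ vanishes on the conormal direction of $C$. The discriminant $\dd=p_{12}^2-p_{11}p_{22}$ is therefore not identically zero. Indeed, otherwise the symbol would be $p\,\partial^2$, with a polynomial $p$ and a polynomial vector field $\partial$ of degree $O(\ep)$. Then $\partial$ would be tangent to every component of $C$ not contained in $\{p=0\}$, contrary to Lemma \ref{fol}.

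\subsection{Small functions}

Let $S$ be the normalization of $\CP^2$ in $K=\C(x_1,x_2,\sqrt\dd)$, an extension of degree $1$ or $2$. The degree of a divisor on $S$ is its intersection number with the preimage of a line. We call an effective divisor \emph{small} if its degree is $O(\ep)$, and a function in $K$ \emph{small} if its polar divisor is small. Sums, products, quotients and partial derivatives of small functions are small. A small function which vanishes on a divisor of degree at least $d/10$ is zero.

The characteristic vector fields
$$\partial_1,\partial_2=p_{11}\partial_{x_1}+(p_{12}\pm\sqrt\dd)\partial_{x_2}$$
and the dual $1$-forms $\partial_1^*,\partial_2^*$ have small coefficients. Let $Z\subset S$ be the preimage of the union of $\{p_{11}\dd=0\}$ and the line at infinity. It is a small divisor. Near a point outside $Z$ there are coordinates $(x,y)$ with $\partial_1y=\partial_2x=0$, and the equation $Pg=0$ becomes
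\begin{equation}\label{laplace}
g_{xy}=a\,g_x+b\,g_y.
\end{equation}
The forms
$$\theta_1=-\frac b\beta\,dx=h_1\partial_1^*,\qquad\theta_2=-\frac a\beta\,dy=h_2\partial_2^*$$
do not depend on the choice of these coordinates. Explicitly, write the equation as $\partial_1\partial_2g=a_1\partial_1g+a_2\partial_2g$, and let $[\partial_1,\partial_2]=b_1\partial_1+b_2\partial_2$. Then $-\beta h_1=a_2-b_2$ and $-\beta h_2=a_1$. In particular, $h_1$ and $h_2$ are linear combinations of $1,q_1/f,q_2/f$ with small coefficients.

Each component of the preimage of $C$ which is not in $Z$ is characteristic. So it is given locally either by $x=0$ or by $y=0$. Let $C_1$ be the union of the components of the first kind, and $C_2$ of the second. Along $C_2$ we have $\gamma_3=\gamma_5=0$ in \eqref{Ploc}, and $\gamma_4$ is a unit. Hence
\begin{equation}\label{ab}
a-\frac\beta y\quad\text{and}\quad\frac by\quad\text{are holomorphic along }C_2.
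\end{equation}
The symmetric statement holds along $C_1$. In particular, $\theta_i$ has residue $-1$ along $C_i$.

\begin{lem}\label{div}
After adding a small divisor to $Z$, and removing its components from $C_1$ and $C_2$, the following hold.
\begin{itemize}
\item[(a)] $\deg C_1+\deg C_2\geq d-O(\ep)$ and $\deg C_1-\deg C_2=O(\ep)$.
\item[(b)] Each of $\Div h_1-(C_2-C_1)$ and $\Div h_2-(C_1-C_2)$ is a difference of small divisors supported on $Z$.
\end{itemize}
\end{lem}

\begin{proof}
The first inequality is clear. Choose $g\in V$ with $\partial_1g\neq0$. This function has order at least $\beta$ along $C_2$ and at least $\beta-1$ along $C_1$, and its other poles form a small divisor. So $\beta\deg C_2-(1-\beta)\deg C_1\leq O(\ep)$. Together with the symmetric inequality, this gives (a).

By \eqref{ab} and the formula for $h_1$, the polar divisor of $h_1$ is $C_1$ plus a small divisor, and $h_1$ vanishes on $C_2$. By (a), its remaining zeros form a small divisor. The same holds for $h_2$. We add these divisors to $Z$.
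\end{proof}

\subsection{The Euler--Poisson--Darboux equation}

Let $D_i=h_i^{-1}\partial_i$ be the frame dual to $\theta_1,\theta_2$. For a pair $u=(u_1,u_2)$, set
$$\ell_1(u)=(1-\beta)u_1-\beta u_2,\qquad\ell_2(u)=(1-\beta)u_2-\beta u_1.$$

\begin{prop}\label{epd}
We have $d\theta_1=\theta_1\wedge\theta_2=-d\theta_2$, so that $[D_1,D_2]=D_2-D_1$. For $g\in V$, the pair $u=(D_1g,D_2g)\in K(w)^2$ satisfies
\begin{equation}\label{system}
D_2u_1=\ell_1(u),\qquad D_1u_2=\ell_2(u).
\end{equation}
\end{prop}

\begin{proof}
Write $d\theta_1=\psi\,\theta_1\wedge\theta_2$. Locally, $\psi=\beta b_y/(ab)$. The function $h_1h_2$ is small by Lemma \ref{div}. The form $d\theta_1=\beta^{-1}b_y\,dx\wedge dy$ is holomorphic outside $Z$, because $b-\beta/x$ is holomorphic along $C_1$. Its poles on $Z$ are small, again by Lemma \ref{div}. Hence $\psi$ is small.

Along $C_2$ the function $b$ has a simple zero, so \eqref{ab} gives $\psi=1$ on $C_2$. As $\deg C_2\geq d/10$, we conclude that $\psi=1$ identically. The formula for $d\theta_2$ follows by symmetry.

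Finally, $D_1=-(\beta/b)\partial_x$ and $D_2=-(\beta/a)\partial_y$. Using \eqref{laplace} and $b_y=ab/\beta$, we get $D_2D_1g=(1-\beta)D_1g-\beta D_2g$. The other equation is symmetric.
\end{proof}

\begin{remark}
Locally, $\theta_1=dA/(A+B)$ and $\theta_2=dB/(A+B)$ for some functions $A,B$, and \eqref{system} is the classical equation $(A+B)g_{AB}+\beta(g_A+g_B)=0$. We do not know a priori that $A$ and $B$ are algebraic.
\end{remark}

\section{Algebraic solutions}

\subsection{A hypergeometric system}

The form $\theta=\theta_1+\theta_2$ is closed. Suppose that $\rho$ is an element of some differential extension of $K(w)$ with
\begin{equation}\label{rho}
d\rho+\rho\,\theta=\theta_1,\qquad\text{that is,}\quad D_1\rho=1-\rho,\quad D_2\rho=-\rho.
\end{equation}
(The model is $\rho=A/(A+B)$.) Then $\theta_1\wedge\theta_2=d\rho\wedge\theta$, and the frame dual to $\theta,d\rho$ is
$$E=\rho D_1+(1-\rho)D_2,\qquad T=D_1-D_2.$$
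The Euler field $E$ commutes with $D_1$ and $D_2$. The system \eqref{system} becomes
\begin{equation}\label{TE}
Tu=M(\rho,E)u,
\end{equation}
where, with $\mu=\kappa+\beta-1$,
$$M(\rho,\kappa)=\frac1\rho\begin{pmatrix}\mu&\beta\\0&0\end{pmatrix}+\frac1{\rho-1}\begin{pmatrix}0&0\\\beta&\mu\end{pmatrix}.$$

\begin{lem}\label{schwarz}
Let $\kappa\in\C$. If the Fuchsian system $du/d\rho=M(\rho,\kappa)u$ has a non-zero solution for which $[u_1:u_2]$ is an algebraic function of $\rho$, then $\kappa\in\{0,\delta/2,\delta\}+\Z$.
\end{lem}

\begin{proof}
The projective monodromy group has a finite orbit on $\CP^1$. The exponents are $0,\mu$ at each of $\rho=0$ and $\rho=1$, and $-\mu\pm\beta$ at infinity. So the projective monodromy at infinity has order at least $1/\delta>5$. This excludes the tetrahedral, octahedral and icosahedral groups, and there is an orbit of length $1$ or $2$.

If there is a fixed point, the sum of three exponents, one from each singular point, is an integer. This gives $\mu\pm\beta\in\Z$, so $\kappa\equiv0$ or $\delta$ modulo $\Z$. Otherwise the monodromy at $0$ or at $1$ exchanges two lines, and has trace zero. Then $\mu\in\frac12+\Z$, so $\kappa\equiv\delta/2$.
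\end{proof}

\subsection{Regularity}

If $[K:\C(x_1,x_2)]=2$, the involution exchanges $\theta_1$ and $\theta_2$. So $\theta$ is in any case a closed rational form on $\CP^2$. We can therefore write
$$\theta=d\Pi+\omega,\qquad\omega=\sum\nu_i\,d\log f_i,$$
with rational functions $\Pi,f_i$, and with $\nu_i\in\C$ linearly independent over $\Q$.

\begin{prop}\label{log}
The function $\Pi$ is constant.
\end{prop}

\begin{proof}
Suppose not. Let $\C(\Sigma)$ be the algebraic closure of $\C(\Pi)$ in $K$, where $\Sigma$ is a smooth projective curve. Then $K$ is the function field of a curve $F$ over $\C(\Sigma)$. Let $\tau\in\C(\Sigma)$ be a local parameter at a pole of $\Pi$, of order $k\geq1$. We first solve \eqref{rho} in the field $\widehat K=K\otimes_{\C(\Sigma)}\C((\tau))$.

Put $\nabla=d+\theta\wedge$. Proposition \ref{epd} gives $\nabla\theta_1=0$. Consider the first de Rham cohomology of a small enough affine open subset of $F$, with coefficients in $d+\omega$. Since $\omega$ is logarithmic, its Gauss--Manin connection has regular singularities \cite[Th\'eor\`eme II.7.9]{De}. This connection sends the class $[\theta_1]$ to $-d\Pi\otimes[\theta_1]$. A non-zero such class would span an irregular subconnection, so $[\theta_1]=0$. Thus
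$$\theta_1=\nabla\rho_0+\psi\,d\tau,\qquad\rho_0,\psi\in K.$$
If $\psi=0$, take $\rho=\rho_0$. Otherwise $\nabla(\psi\,d\tau)=0$ gives $d\log\psi+\theta=p\,d\tau$. This form is closed, so $p\in\C(\Sigma)$, and $p$ has a pole of order $k+1$ at $\tau=0$. Hence $\chi'+p\chi=1$ has a solution $\chi\in\C((\tau))$, and we take $\rho=\rho_0+\chi\psi$.

In each of the two cases below, we expand the pairs $u=(D_1g,D_2g)$ as Puiseux series whose coefficients are algebraic functions of $\rho$. We show that every non-zero $u$ has order $0$, with leading coefficient a solution of the system of Lemma \ref{schwarz} for $\kappa=0$. This gives $\dim V\leq2$, a contradiction.

\smallskip
\emph{Case 1: $\rho\notin\C((\tau))$.} Then $\widehat K(w)$ is finite over $\C((\tau))(\rho)$. It embeds in the field of Puiseux series in $\tau$ over $\overline{\C(\rho)}$, on which $\partial_\tau$ and $\partial_\rho$ act termwise. Write $\theta=\theta_\tau d\tau+\theta_\rho d\rho$. Here $\theta_\tau$ has order $-k-1$ and a constant leading coefficient, while $\theta_\rho$ has non-negative order. We have
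$$E=\theta_\tau^{-1}\partial_\tau,\qquad T=\partial_\rho-\theta_\rho E,$$
and $E$ raises orders by at least $k$. So if $u=\tau^ju^0+\cdots$ with $u^0\neq0$, then \eqref{TE} gives $du^0/d\rho=M(\rho,0)u^0$.

Put $G=\rho u_1+(1-\rho)u_2$ and $v=u_1-u_2$, and define $G^0,v^0$ likewise from $u^0$. With $Q=\rho(1-\rho)$, the system for $u^0$ reads
$$\frac{dG^0}{d\rho}=0,\qquad\frac d{d\rho}\bigl(Q^{1-\beta}v^0\bigr)=-\delta\,G^0Q^{-\beta}.$$
Neither $Q^{-\beta}$ nor $Q^{\beta-1}$ has an algebraic primitive, as their periods along the Pochhammer contour are non-zero. Hence $G^0=0$, and $v^0$ is a non-zero constant multiple of $Q^{\beta-1}$.

Next, \eqref{TE} gives $TG=Ev$, that is, $\partial_\rho G=Ev+\theta_\rho EG$. As $G$ has order greater than $j$, the last term has order greater than $j+k$. So the derivative of the coefficient of $\tau^{j+k}$ in $G$ is a non-zero constant times $jv^0$. This coefficient is algebraic, and therefore $j=0$.

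\smallskip
\emph{Case 2: $\rho\in\C((\tau))$.} Since $d\rho\wedge\theta\neq0$, the function $\rho$ is not constant and $\omega|_F\neq0$. From $\theta_1|_F=\rho\,\omega|_F$ we get $\rho\in K$, hence $\rho\in\C(\Sigma)$. In particular, $\Pi$ is an algebraic function of $\rho$.

Some $f_i$ is non-constant on $F$. At one of its zeros, $\omega|_F$ has a residue $\nu\neq0$. Expand in a local parameter $z$ at this place, and let $\bar f_i\in\overline{\C(\rho)}$ be the leading coefficient of $f_i$. Modulo operators which raise the order,
$$E=\nu^{-1}z\partial_z,\qquad T=\partial_\rho-\frac d{d\rho}\Bigl(\Pi+\sum\nu_i\log\bar f_i\Bigr)E.$$
Let $u=z^ju^0+\cdots$ and $\kappa=j/\nu$. By \eqref{TE}, the vector $e^{-\kappa\Pi}\prod\bar f_i^{\,-\kappa\nu_i}u^0$ solves the Fuchsian system with matrix $M(\rho,\kappa)$. It must have moderate growth at the poles of $\Pi$, so $\kappa=0$ and $j=0$.
\end{proof}

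\subsection{Large residues force high vanishing}

Let $H\subset S$ be the preimage of a general line. It is a smooth irreducible curve. At a point $p\in H\cap Z$, choose a local coordinate $z$ on $H$ and a branch of $w$, and write
$$\theta_i|_H=s_i\frac{dz}z,\qquad s=s_1+s_2,\qquad\vartheta=z\frac d{dz}.$$
By Proposition \ref{log}, $s$ is holomorphic. Its value $\nu_p=s(0)$ is the residue of $\theta|_H$. The quotient $s_1/s_2$ is not constant, since it has poles at $H\cap C_1$.

Let $n_p\geq1$ be the least integer such that $|\ord_ps_i|\leq n_p$ and $\ord_pD_ig\geq-n_p$ for $i=1,2$ and all $g\in V$. We have $s_i=h_i\partial_i^*(\vartheta)$ and $D_i=h_i^{-1}\partial_i$, and the coefficients of $\partial_i,\partial_i^*$ are small. So Lemma \ref{div} and \eqref{local} give
\begin{equation}\label{np}
\sum_{p\in H\cap Z}n_p=O(\ep).
\end{equation}

\begin{prop}\label{vanish}
If $\re\nu_p\geq10n_p$, then some non-zero $g\in V$ satisfies
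$$\ord_p(D_1g,D_2g)\geq\re\nu_p-2n_p.$$
\end{prop}

\begin{proof}
Write $\nu=\nu_p$, $n=n_p$ and $e_i=\ord_ps_i$, and let $\Bbbk=\C((z^{1/m}))$.

\smallskip
\emph{Step 1: the Euler operator.} For each integer $j\geq-n$, the operator $\vartheta+s$ is bijective on $z^j\C[[z]]$. So there are unique series $\rho_1,\rho_2\in z^{-n}\C[[z]]$ with
$$\vartheta\rho_i+s\rho_i=s_i.$$
They satisfy $\rho_1+\rho_2=1$, and $\rho_i/s_i$ is a unit with value $1/(\nu+e_i)$. In particular $\ord\rho_i=e_i$, so either $e_1=e_2$ or $e_1e_2=0$. The series $\rho_1$ is not constant, because $s_1/s_2$ is not.

Let $\mathcal O\subset K(w)$ be the local ring of the chosen lift of $H$. Adjoin an indeterminate $\rho$, and extend $D_1,D_2$ by \eqref{rho}. Restriction to $H$, with $\rho\mapsto\rho_1$, is a homomorphism $\mathcal O[\rho]\to\Bbbk$ under which $s_1D_1+s_2D_2$ corresponds to $\vartheta$. Let a solution of \eqref{system} in $\mathcal O[\rho]^2$ have restriction $u\in\Bbbk^2$. Then the $D_1$-derivative of its first entry restricts to
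$$u_{11}:=\frac{\vartheta u_1-s_2\ell_1(u)}{s_1}.$$
Its $E$-derivative is again a solution, and restricts to $\E u$, where
\begin{equation}\label{Eop}
(\E u)_i:=\frac{\rho_i}{s_i}\Bigl(\vartheta u_i+\frac{\vartheta\rho_i}{\rho_i}\,\ell_i(u)\Bigr).
\end{equation}
These formulas define $u_{11}$ and $\E u$ for every $u\in\Bbbk^2$.

The operator $\E$ does not lower orders. On leading coefficients of order $j$ it acts by the matrix
$$\begin{pmatrix}\nu+e_1&0\\0&\nu+e_2\end{pmatrix}^{-1}\begin{pmatrix}j+(1-\beta)e_1&-\beta e_1\\-\beta e_2&j+(1-\beta)e_2\end{pmatrix}.$$
As $e_1=e_2$ or $e_1e_2=0$, its two eigenvalues have the form
\begin{equation}\label{eig}
\frac{j+c_i}{\nu+c_i'}\qquad(i=1,2),
\end{equation}
where $c_i,c_i'\in[-n,n]$ are real and independent of $j$. Each complex number occurs at most twice in this list, and the real parts tend to $+\infty$ with $j$.

Apply the Jordan decomposition to the finite-dimensional subquotients of the order filtration, and pass to the limit. Every $u\in\Bbbk^2$ is then a $z$-adically convergent sum $\sum u^\kappa$ of generalized eigenvectors, with $\ord u=\min\ord u^\kappa$. The generalized eigenspaces have dimension at most $2$. If $u^\kappa\neq0$ has order $j$, then $\kappa$ is one of the numbers \eqref{eig}.

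\smallskip
\emph{Step 2: the least eigenvalue.} Order $\C$ lexicographically, by real and then imaginary part. Let $g\in V$ be non-zero, let $u$ be the restriction of $(D_1g,D_2g)$, and let $\kappa_0$ be the least $\kappa$ with $u^\kappa\neq0$. We claim that
\begin{equation}\label{claim}
\kappa_0\in\{0,\delta/2,\delta\}+\Z.
\end{equation}
We may assume $\kappa_0\neq0$. The field $K(w)$ has transcendence degree $2$, so $\Psi(D_1g,D_2g,D_1^2g)=0$ for some non-zero polynomial $\Psi$ with complex coefficients. Apply the ring homomorphism $e^{\sigma E}:\mathcal O[\rho]\to\mathcal O[\rho][[\sigma]]$ and restrict to $H$. We get $\Psi(U_1,U_2,U_{11})=0$, where
$$U=e^{\sigma\E}u=\sum_\kappa e^{\kappa\sigma}\bigl(u^\kappa+\sigma(\E-\kappa)u^\kappa\bigr).$$
In this identity, the coefficient of each power of $z$ is a finite combination of the linearly independent series $\sigma^ie^{\kappa\sigma}$.

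Among the non-zero homogeneous parts $\Psi_l$ of $\Psi$, take the one for which $l\kappa_0$ is least. Extract the coefficient of $e^{l\kappa_0\sigma}$, and then that of the highest power of $\sigma$. This gives
$$\Psi_l(\bar u_1,\bar u_2,\bar u_{11})=0$$
for a non-zero $\bar u$ with $\E\bar u=\kappa_0\bar u$. Indeed, $\bar u$ is $(\E-\kappa_0)u^{\kappa_0}$ if this is non-zero, and $u^{\kappa_0}$ otherwise.

Put $\mu=\kappa_0+\beta-1$. The eigenvector equation gives
\begin{equation}\label{u11}
\bar u_{11}=\ell_1(\bar u)+\frac{\mu\bar u_1+\beta\bar u_2}{\rho_1}.
\end{equation}
For independent variables $\bar u_1,\bar u_2,\rho_1$, the right-hand side is transcendental over $\C(\bar u_1,\bar u_2)$. Hence substituting \eqref{u11} into $\Psi_l$ yields a non-zero binary form over $\C(\rho_1)$ which vanishes at $\bar u$. So $[\bar u_1:\bar u_2]$ is an algebraic function of $\rho_1$. By \eqref{Eop}, the eigenvector equation can also be written as
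$$\vartheta\bar u=\kappa_0s\,\bar u+(\vartheta\rho_1)M(\rho_1,\kappa_0)\bar u.$$
Since $\vartheta\rho_1\neq0$, this algebraic function is the projectivization of a solution of the system with matrix $M(\rho,\kappa_0)$. Lemma \ref{schwarz} now gives \eqref{claim}.

\smallskip
\emph{Step 3: conclusion.} The generalized eigenspaces for $0$, $\delta/2$ and $\delta$ have total dimension at most $6$. Since $\dim V=7$, some non-zero $g\in V$ has $u^0=u^{\delta/2}=u^\delta=0$. As $\ord u\geq-n$, formula \eqref{eig} gives $\re\kappa_0\geq-2n/(9n)>-1/2$. By \eqref{claim}, it follows that $\kappa_0\geq1$.

Thus every eigenvalue occurring in $u$ has real part at least $1$. One of them is of the form \eqref{eig} with $j=\ord u$. For this one,
$$j+c_i\geq\frac{|\nu+c_i'|^2}{\re(\nu+c_i')}\geq\re\nu-n.\qedhere$$
\end{proof}

\section{End of the proof}

\subsection{A second Wronskian}

By \eqref{system} and the relation $[D_1,D_2]=D_2-D_1$, induction shows that
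\begin{equation}\label{mixed}
D_2D_1^kg\ \text{ is a constant linear combination of }\ D_1g,\dots,D_1^kg,\ D_2g.
\end{equation}
The same holds with the indices exchanged. Consider the $V^*$-valued functions
\begin{equation}\label{rows}
D_1g,\dots,D_1^{k_1}g,\quad D_2g,\dots,D_2^{k_2}g.
\end{equation}
They are independent for $k_1=k_2=1$. If increasing neither $k_1$ nor $k_2$ by one enlarges their span, then \eqref{mixed} shows that the span is stable under $D_1$ and $D_2$. By Remark \ref{stable} it then has rank $7$. So we can choose $k_1,k_2\geq1$ with $k_1+k_2=7$ such that the determinant $W$ of \eqref{rows}, in a basis of $V$, is non-zero. Since $W^m\in K$,
\begin{equation}\label{zero}
\sum_{p\in H}\ord_pW=0.
\end{equation}

\subsection{Counting zeros}

\begin{proof}[Proof of Theorem \ref{main}]
We estimate the terms of \eqref{zero}. Outside $Z\cup C_1\cup C_2$, the function $W$ is holomorphic.

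Along $C_2=\{y=0\}$, the fields $D_1$ and $D_2$ are units times $y^{-1}\partial_x$ and $y\partial_y$. By row operations, $W$ is a unit times $y^{-k_1(k_1+1)/2}$ times the determinant with rows
$$\partial_x^kg\quad(1\leq k\leq k_1),\qquad y\partial_y\prod_{i=0}^{k-2}(y\partial_y-\beta-i)\,g\quad(1\leq k\leq k_2).$$
By \eqref{local}, these rows have order at least $\beta$ and $\beta+k-1$, respectively. So
$$\ord_{C_2}W\geq7\beta+\frac{k_2(k_2-1)}2-\frac{k_1(k_1+1)}2,$$
and symmetrically along $C_1$. The two lower bounds add up to $14\beta-7=-7\delta$. Since $\deg C_1-\deg C_2=O(\ep)$, the points of $H\cap(C_1\cup C_2)$ contribute at least $-O(\ep)$ to \eqref{zero}.

Now let $p\in H\cap Z$. On $H$ we have $s_1D_1^{k+1}g=\vartheta D_1^kg-s_2D_2D_1^kg$. By \eqref{mixed} and symmetry, all the functions \eqref{rows} attached to a given $g$ have order at least $\ord_p(D_1g,D_2g)-O(n_p)$. In particular, $\ord_pW\geq-O(n_p)$. If $\re\nu_p\geq10n_p$, compute $W$ in a basis of $V$ containing the element given by Proposition \ref{vanish}. In both cases we obtain
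$$\ord_pW\geq\re\nu_p-O(n_p).$$

The form $\theta|_H$ has residue $-1$ at each point of $H\cap(C_1\cup C_2)$, and no other pole outside $Z$. By the residue theorem and Lemma \ref{div},
$$\sum_{p\in H\cap Z}\nu_p=\deg C_1+\deg C_2\geq d-O(\ep).$$
Combining these estimates with \eqref{np} and \eqref{zero}, we find that $0\geq d-O(\ep)$. As $\ep=\delta d$, this is impossible once $\delta_0$ is small enough.
\end{proof}

\end{document}
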